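\documentclass[10pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Zj}{\mathcal{Z}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Inn}{Inn}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\cel}{cel}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Aff}{Aff}
\newcommand{\AInn}{\overline{\Inn}}

\begin{document}
\title{Outer conjugacy of Rohlin automorphisms\\ of exact $\Zj$-stable $C^*$-algebras}
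\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $A$ be a unital separable exact $C^*$-algebra absorbing the Jiang-Su algebra $\Zj$. We classify up to outer conjugacy the automorphisms of $A$ with a projection-free Rohlin property. A complete invariant is the conjugacy class in the quotient of the outer automorphism group by the commutators of approximately inner automorphisms, and every class occurs. Simplicity, nuclearity, the UCT and property (SI) are not assumed.

We compute the approximately inner part of the invariant when $A$ is the tensor product of an AF algebra with $\Zj$. It follows that asymptotically unitarily equivalent Rohlin automorphisms need not be outer conjugate.
\end{abstract}

\section{Introduction}
Absorption of the Jiang-Su algebra $\Zj$ \cite{JS} is the $C^*$-analogue of the McDuff property. Connes' classification of automorphisms \cite{Con} has a part which holds for every McDuff factor, injective or not: the approximately inner automorphisms with no centrally trivial non-zero power form one outer conjugacy class. One would like a theorem of the same scope for $\Zj$-stable $C^*$-algebras.

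Kishimoto proved that Rohlin automorphisms of a UHF algebra are unique up to outer conjugacy \cite{Ki}. The intertwining argument of Evans and Kishimoto \cite{EK} then led to classifications on Kirchberg algebras by Nakamura \cite{Na} and on AH algebras of real rank zero by Matui \cite{Ma}. Sato dispensed with projections and proved that all automorphisms of $\Zj$ with the weak Rohlin property are outer conjugate \cite{Sa}. These results have been extended to amenable groups, by Gabe and Szab\'o for Kirchberg algebras \cite{GS} and recently by Gardella for stably finite classifiable algebras \cite{Ga}. All of them concern simple nuclear algebras. For general algebras, Rohlin actions of finite groups \cite{Iz} and Rohlin flows \cite{Sz2} are classified by approximate unitary equivalence. For single automorphisms that relation is too coarse, already on irrational rotation algebras.

In this paper we classify Rohlin automorphisms of all unital separable exact $\Zj$-stable $C^*$-algebras. We write $A^\infty=\ell^\infty(\N,A)/c_0(\N,A)$ and $A_\infty=A^\infty\cap A'$, and we keep the letter $\alpha$ for the automorphisms of these algebras induced by $\alpha\in\Aut(A)$.

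\begin{definition}
An automorphism $\alpha$ of a unital separable $C^*$-algebra $A$ has the {\it $\Zj$-Rohlin property} if for every unitary $z\in\Zj$ there is a unital $*$-homomorphism $\varphi:\Zj\to A_\infty$ with
\[\alpha\circ\varphi=\varphi\circ\Ad z.\]
\end{definition}

This property is invariant under outer conjugacy. Let $\sigma$ be the shift on $\Zj\cong\bigotimes_\Z\Zj$, which has the weak Rohlin property \cite{Sa}, \cite{MS}. By Sato's theorem $\sigma$ is outer conjugate to $\sigma\otimes\bigotimes_\N\Ad z$ for every $z$. So $\alpha$ has the $\Zj$-Rohlin property whenever it is outer conjugate to $\alpha\otimes\sigma$. This covers automorphisms of $\Zj$-stable algebras with the classical Rohlin property or with finite Rohlin dimension with commuting towers \cite{Sz1}. It also covers strongly outer automorphisms of simple, stably finite, nuclear $\Zj$-stable algebras \cite[Corollary B]{Ga}.

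Let $\AInn(A)$ be the group of approximately inner automorphisms, and put
\[N(A)=\Inn(A)\cdot[\AInn(A),\AInn(A)],\qquad \Gamma(A)=\Aut(A)/N(A).\]
The commutator subgroup here is the algebraic one. Thus $\Gamma(A)$ is an extension of $\Aut(A)/\AInn(A)$ by the abelian group $\AInn(A)/N(A)$.

\begin{theorem}\label{ThmA}
Let $A$ be a unital separable exact $\Zj$-stable $C^*$-algebra. Two automorphisms of $A$ with the $\Zj$-Rohlin property are outer conjugate if and only if their images in $\Gamma(A)$ are conjugate. Every element of $\Gamma(A)$ is the image of an automorphism with the $\Zj$-Rohlin property.
\end{theorem}

So, beyond approximate unitary equivalence, the only obstructions to outer conjugacy are abelian ones. The second theorem locates them in the central sequence algebra. We denote by $CU(B)$ the norm closure of the commutator subgroup of the unitary group $U(B)$.

\begin{theorem}\label{ThmB}
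For $A$ as above and $\theta\in\Aut(A)$, the following are equivalent.
\begin{enumerate}
\item[\rm(i)] $\theta\in N(A)$.
\item[\rm(ii)] $\theta=\lim_n\Ad u_n$ for unitaries $u_n\in A$ such that $(u_{l_n}^*u_{m_n})_n\in CU(A_\infty)$ whenever $l_n,m_n\to\infty$.
\item[\rm(iii)] Up to an inner automorphism, $\theta$ is a single commutator of approximately inner automorphisms.
\end{enumerate}
\end{theorem}

In these terms Sato's theorem says that $\Gamma(\Zj)$ is trivial. We do not compute $\Gamma(A)$ for general $A$. We do compute $\AInn(A)/N(A)$ for $A=B\otimes\Zj$ with $B$ any unital AF algebra, and we find that it can separate asymptotically unitarily equivalent automorphisms (Example \ref{Ex}).

The main step is Theorem \ref{Stab}, which extends the stability theorem \cite[Theorem 5.3]{Sa} from $\Zj$ to exact algebras. The method of Herman and Ocneanu \cite{HO} turns short paths of central unitaries into coboundaries. In the stably finite case such paths have come from the fine structure of the algebra at hand. We obtain them instead from a Hermitian form attached to a long path, by cancelling almost all of its positive part against its negative part. The form is Liv\v{s}ic's triangular model \cite{Br}, and the relation between its signature and the determinant is familiar from the Maslov index \cite{BL}. The cancellation uses random matrices in the manner of Haagerup and Thorbj{\o}rnsen \cite{HT}; see also \cite{Oz}. This is the only place where exactness is needed. For a large class of simple $\Zj$-stable algebras, Lin earlier bounded the length of such paths in the algebra itself \cite{Lin}.

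Section 2 proves a comparison result in central sequence algebras, and Section 3 deduces the bound on lengths. Section 4 is devoted to stability. Theorems \ref{ThmA} and \ref{ThmB} are proved in Section 5, and Section 6 contains the examples.

We close with some notation. Tensor products are minimal, and $x\otimes1$ is often written $x$. The tracial state space $T(B)$ may be empty. Traces are extended to matrices without normalization, and $d_\tau(a)=\lim_m\tau(a^{1/m})$ for $a\geq0$. We write $[x,y]=xyx^{-1}y^{-1}$, and $x\approx_\e y$ for $\|x-y\|\leq\e$. The infimum of the lengths of unitary paths from $1$ to $u$ is $\cel(u)$. We put $Q_2=M_{2^\infty}$ and $Q_3=M_{3^\infty}$. We use freely that $\Zj\cong\Zj\otimes\Zj\cong\Zj^{\otimes\infty}$ and that the flip on $\Zj\otimes\Zj$ is approximately inner \cite{JS}.

\section{Comparison in central sequence algebras}
In Sections 2--4, $A$ is a unital exact $C^*$-algebra and $A_0\subset A$ is a $C^*$-subalgebra. We shall need $A_0=A$ and $A_0=\C1$. For a unital nuclear $C^*$-algebra $D$ put
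\[\cF(D)=(A\otimes D)^\infty\cap(A_0\otimes1)'.\]
Then $M_n(\cF(D))=\cF(D\otimes M_n)$, and there are natural unital $*$-homomorphisms $\cF(D)\otimes D'\to\cF(D\otimes D')$.

The first lemma is a variant of an argument of Cuntz and Pedersen \cite{CP}.

\begin{lemma}\label{CP}
Let $B$ be a unital $C^*$-algebra, $p\in B$ a projection and $b\in B_+$ a full element, with $\tau(p)<\tau(b)$ for all $\tau\in T(B)$. Then there are $c<1$ and $x_1,\dots,x_r\in B$ with $\sum x_k^*x_k=p$ and $\sum x_kx_k^*\leq cb$.
\end{lemma}
\begin{proof}
For positive $y,y'$, write $y\prec y'$ if $y=\sum x_k^*x_k$ and $\sum x_kx_k^*\leq y'$ for some finite family. This relation respects sums and positive scalars. It is transitive by the Riesz decomposition property \cite[1.4.10]{Ped}.

By compactness there is $c_0\in(0,1)$ with $\tau(c_0b-p)>0$ for all $\tau$. The finite sums $\sum(y_k^*y_k-y_ky_k^*)$ form a real vector space $V$. The set $c_0b-p+V$ meets the open cone of positive invertible elements, since otherwise the Hahn-Banach theorem would give a tracial state with $\tau(c_0b-p)\leq0$. Hence $p+z\prec c_0b+z$ for some $z=\sum y_ky_k^*$. By induction, $mp+z\prec mc_0b+z$ for all $m$. As $b$ is full, $z\prec Lb$ for some $L>0$. Thus $p\prec(c_0+L/m)b$, and we take $m$ large.
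\end{proof}

We use the following consequence of \cite[Theorems 4.5 and 8.7]{HT}, where the $g_k$ are independent complex Gaussian matrices.

\begin{theorem}[Haagerup-Thorbj{\o}rnsen]\label{HT}
Let $x_1,\dots,x_r$ be elements of an exact $C^*$-algebra such that $p=\sum x_k^*x_k$ is a projection and $\|\sum x_kx_k^*\|\leq c<1$. For all large $d$ there are $g_1,\dots,g_r\in M_d$ of norm at most $3$ such that $s=\sum x_k\otimes g_k$ satisfies $s^*s\geq\frac12(1-\sqrt c)^2\,p\otimes1$.
\end{theorem}

The size $d$ is not controlled. This does no harm, because the $g_k$ commute with $A$ whatever their size.

\begin{proposition}\label{Comp}
Let $Q$ be $Q_2$ or $Q_3$. Let $p$ be a projection and $a$ a positive element in $M_n(\cF(D))$, with $\tau(p)\leq d_\tau(a)$ for all $\tau\in T(\cF(D))$. Then in $M_{n+1}(\cF(D\otimes Q))$, $p\oplus0$ is equivalent to a projection in the hereditary subalgebra generated by $a\oplus1$.
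\end{proposition}
\begin{proof}
We may assume $\|a\|\leq1$. By compactness there is $m$ such that the full contraction $b=a^{1/m}\oplus1$ satisfies $\tau(p)<\tau(b)$ for all $\tau$. Take $x_1,\dots,x_r$ and $c$ from Lemma \ref{CP}, and fix $c'\in(c,1)$.

Represent $p$ by projections $p_j$ in the exact algebra $M_{n+1}(A\otimes D)$, and $x_k$ by elements $x_{k,j}=x_{k,j}p_j$. For large $j$ we multiply on the right by $(\sum_kx_{k,j}^*x_{k,j})^{-1/2}$, computed in the corner of $p_j$. This arranges
\[\sum_kx_{k,j}^*x_{k,j}=p_j,\qquad\Big\|\sum_kx_{k,j}x_{k,j}^*\Big\|\leq c'.\]
For each such $j$, take $g_{k,j}$ from Theorem \ref{HT} in a unital matrix subalgebra of $Q$. Then $g_k=(1\otimes g_{k,j})_j$ belongs to $\cF(D\otimes Q)$. The element $s=\sum x_kg_k$ satisfies $s=sp$ and $s^*s\geq\delta p$ for some $\delta>0$. So $s(s^*s)^{-1/2}$ is a partial isometry with initial projection $p$. Its range projection is dominated by $\delta^{-1}ss^*\leq9r\delta^{-1}b$.
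\end{proof}

\section{Exponential length of unitaries with zero determinant}
For a unital $C^*$-algebra $B$, let $SU(B)$ be the set of products $e^{ih_n}\cdots e^{ih_1}$, where the $h_j\in B$ are self-adjoint and $\tau(\sum_jh_j)=0$ for all $\tau\in T(B)$. It is a group, and it is respected by unital $*$-homomorphisms.

\begin{proposition}\label{Len}
Let $Q$ be $Q_2$ or $Q_3$. Every $w\in SU(\cF(D))$ satisfies $\cel(w)\leq11\pi$ in $\cF(D\otimes Q)$.
\end{proposition}

We first attach a matrix to an element $W=e^{ih_n}\cdots e^{ih_1}$ of $SU(B)$. By subdividing and adding zeros, we may assume that $\|h_j\|<\pi$ and $n=2m$ with $m\geq3$. Put $a_j=\tan(h_j/2)$, so that
\[(a_j-i)(a_j+i)^{-1}=-e^{ih_j},\qquad\arg(a_j+i)=(\pi-h_j)/2.\]
Let $X\in M_n(B)$ be the lower triangular matrix with diagonal entries $a_j+i$ and all entries below the diagonal equal to $2i$. It is invertible. Let $\xi$ be the column $(1,\dots,1)^t$ and $e$ the projection $\xi\xi^*/n$. Then
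\begin{equation}\label{model}
X=S+ine\ \text{ with }S=S^*,\qquad W=1-2i\,\xi^*X^{-1}\xi.
\end{equation}
To check the second formula, let $v=X^{-1}\xi$ and $W_j=1-2i(v_1+\dots+v_j)$. The $j$-th row of $Xv=\xi$ reads $(a_j+i)v_j=W_{j-1}$. So $W_j=W_{j-1}-2iv_j=-e^{ih_j}W_{j-1}$, and $W_n=W$ as $n$ is even.

We regard $S_0=(1-e)S(1-e)$ as an element of $M_{n-1}(B)$. The vanishing of the determinant bounds its signature.

\begin{lemma}\label{Sig}
For every $\tau\in T(B)$, both $d_\tau((S_0)_+)$ and $d_\tau((S_0)_-)$ are at least $m-2$.
\end{lemma}
\begin{proof}
We work over $\pi_\tau(B)''$. Let $Y$ be a $k\times k$ matrix with positive invertible imaginary part. Its spectrum lies in the upper half plane, and we put $\nu(Y)=\pi^{-1}\im\tau(\log Y)$. The formula $\log Y=\int_0^\infty((1+t)^{-1}-(Y+t)^{-1})\,dt$ gives $\nu(Y)\geq0$. Applying this to $-Y^{-1}$ gives $\nu(Y)\leq k$.

Let $k=n$. The compression $Y_0=(1-e)Y(1-e)$ and the Schur complement $Y_1=(eY^{-1}e)^{-1}$ also have positive invertible imaginary parts, and
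\[\nu(Y)=\nu(Y_0)+\nu(Y_1).\]
Indeed, this holds at $Y=i1$. Along the segment from $i1$ to $Y$ both sides have the same derivative, since $\tau(Y^{-1}\dot Y)$ is additive on products and vanishes on the unitriangular factors of the Schur decomposition. Consequently
\[\nu(X+i\e)-1\leq\nu(S_0+i\e)\leq\nu(X+i\e),\qquad\e>0.\]
As $X$ is triangular, $\nu(X+i\e)$ tends to $\sum_j\tau(\pi-h_j)/2\pi=m$ when $\e\to0$. Let $n_+,n_0,n_-$ be the traces of the positive, zero and negative spectral projections of $S_0$. Then $\nu(S_0+i\e)\to n_-+n_0/2$, so
\[m-1\leq n_-+n_0/2\leq m.\]
If $f\leq1-e$ is the kernel projection of $S_0$, then $Xf=eXf$. Since $X$ is invertible, this gives $n_0\leq\tau(e)=1$. The lemma follows from $n_++n_0+n_-=2m-1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Len}]
Let $r=8$ if $Q=Q_2$ and $r=9$ if $Q=Q_3$. We apply the construction above to $B=\cF(D)$ and $W=w^r$. Put
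\[\widetilde X=X\oplus1\oplus(-1),\qquad\widetilde S_0=S_0\oplus1\oplus(-1).\]
By Lemma \ref{Sig} and Proposition \ref{Comp}, there are projections $q_\pm\in M_{n+2}(\cF(D\otimes Q))$, each equivalent to $1_{m-2}$, in the hereditary subalgebras generated by $(\widetilde S_0)_\pm$. They are orthogonal to each other and to $e$. Put $q=q_++q_-$ and $P=1-q$. Then $e\leq P$, and $\tau(P)=6$ for every tracial state $\tau$ of $\cF(D\otimes Q)$.

The element $q\widetilde Xq=q_+(\widetilde S_0)_+q_+-q_-(\widetilde S_0)_-q_-$ is self-adjoint and invertible in the corner of $q$. Hence the Schur complement
\[Y=P\widetilde XP-P\widetilde Xq(q\widetilde Xq)^{-1}q\widetilde XP\]
has the form $Y=S'+ine$ with $S'$ self-adjoint, and $Y^{-1}=P\widetilde X^{-1}P$.

We now compute in the corner of $P$. By (\ref{model}), the copy $W_e=\xi W\xi^*/n$ of $W$ satisfies
\[W_e=e-2in\,eY^{-1}e=eY^*Y^{-1}e.\]
Consider the unitaries $V=W_e+(P-e)$ and $R=(S'-in)(S'+in)^{-1}$. Treating the rows $e$ and $P-e$ separately, we get
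\[(R+V)(S'+in)=eY^*+W_eY+2(P-e)Y.\]
Multiplied on the right by $Y^{-1}$, this becomes a triangular matrix with diagonal entries $2W_e$ and $2(P-e)$. So $R+V$ is invertible, that is, $-1$ is not in the spectrum of $R^*V$. Also $1$ is not in the spectrum of $R$. Therefore $\cel(V)\leq3\pi$ in the corner of $P$.

By Proposition \ref{Comp} again, there is a partial isometry $y$ over $\cF(D\otimes Q\otimes Q)$ with $y^*y=P$ and $yy^*\leq1_7$. The column $\eta=y\xi/\sqrt n$ is an isometry, and
\[yVy^*+1_7-yy^*=\eta W\eta^*+1_7-\eta\eta^*.\]
The direct sum of this unitary with $1$ is conjugate to $1_7\oplus W$, by the unitary $\left(\begin{smallmatrix}1-\eta\eta^*&\eta\\ \eta^*&0\end{smallmatrix}\right)$. Thus $\cel(w^r\oplus1_{r-1})\leq3\pi$. The usual rotations join $w^r\oplus1_{r-1}$ to $w\otimes1_r$ by a path of length at most $(r-1)\pi$. Since $Q\otimes Q\otimes M_r\cong Q$, the proof is complete.
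\end{proof}

\section{Stability for automorphisms of exact $C^*$-algebras}
\begin{lemma}\label{Comm}
If $x,y$ are unitaries in a unital $C^*$-algebra $B$, then $[x,y]\otimes1\in SU(B\otimes\Zj)$.
\end{lemma}
\begin{proof}
We may take $B$ to be the full $C^*$-algebra of the free group on $x,y$. Then $K_0(B\otimes\Zj)=\Z[1]$ by \cite{Cu}. In a unital $\Zj$-stable algebra, a unitary with zero $K_1$-class is connected to $1$ \cite{Ji}. So $[x,y]\otimes1=e^{ih_n}\cdots e^{ih_1}$ for some self-adjoint $h_j\in B\otimes\Zj$.

On the other hand $[x,y]\oplus1=[x\oplus x^*,y\oplus1]$ lies in $SU(M_2(B))$, because $x\oplus x^*$ is a product of exponentials. The two factorizations together give a loop of unitaries whose determinant is $\tau\mapsto\tau(\sum h_j)/2\pi$. The determinant of a loop is the pairing with its Bott class in $K_0$ \cite{HS}. So $\tau(\sum h_j)=2\pi m$ for an integer $m$ independent of $\tau$, and we append the factor $e^{-2\pi im}$.
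\end{proof}

The next lemma is the computation of \cite{HO}. Let $e_j$, $j\in\Z/k$, be the diagonal minimal projections of $M_k$, and $s_k\in M_k$ the cyclic shift with $\Ad s_k(e_j)=e_{j+1}$.

\begin{lemma}\label{Tower}
Let $\beta\in\Aut(B)$ and $w\in U(B)$. Put $w_0=1$ and $w_{j+1}=w\beta(w_j)$. Let $P:[0,1]\to U(B)$ be an $L$-Lipschitz path from $1$ to $w_k$, and set
\[v=\sum_{j=0}^{k-1}v_j\otimes e_j,\qquad v_j=w_j\,\beta^{j-k}(P(j/k))^*.\]
Then $w\,(\beta\otimes\Ad s_k)(v)\approx_{L/k}v$.
\end{lemma}
\begin{proof}
The formula for $v_j$ gives $v_k=1=v_0$, and $w\beta(v_j)\approx_{L/k}v_{j+1}$ for $0\leq j<k$.
\end{proof}

As in \cite{Sa}, we pass from UHF algebras to $\Zj$ through a generalized dimension drop algebra. We split the unitary into two factors, each trivial at one end of the interval, so that no two-parameter homotopy is needed.

\begin{proposition}\label{Key}
Let $\alpha\in\Aut(A)$ satisfy $\alpha(A_0)=A_0$. Let $w\in\cF(\C)$ be a unitary with $w\otimes1\in SU(\cF(\Zj))$. For every $\e>0$ there are $z\in U(\Zj)$ and $v\in U(\cF(\Zj))$ such that
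\[w\,(\alpha\otimes\Ad z)(v)\approx_\e v.\]
\end{proposition}
\begin{proof}
Let $D=C([0,1])\otimes\Zj$, and let $t$ be the coordinate function, which is central in $\cF(D)$. We regard $\cF(\Zj)$ as the constant functions in $\cF(D)$, and denote the evaluations at the end points by $\ev_0,\ev_1$. The same conventions apply with further tensor factors.

Write $w=e^{ih_n}\cdots e^{ih_1}$ as in the definition of $SU(\cF(\Zj))$, and put
\[w'=e^{ith_n}\cdots e^{ith_1},\qquad w''=ww'^*.\]
For $\tau\in T(\cF(D))$, the functional $\tau(t\,\cdot)$ is a positive trace on $\cF(\Zj)$. So $w'$ and $w''$ belong to $SU(\cF(D))$. Also $\ev_0(w')=1$ and $\ev_1(w'')=1$.

Let $k$ be a power of $2$ and $l$ a power of $3$, with $24\pi(1/k+1/l)\leq\e$. Form $w'_k$ as in Lemma \ref{Tower}, for the automorphism $\alpha\otimes\id$. It lies in $SU(\cF(D))$, and $\ev_0(w'_k)=1$. Proposition \ref{Len} gives a $12\pi$-Lipschitz path $P$ from $1$ to $w'_k$ in $U(\cF(D\otimes Q_2))$. The path $P\cdot\ev_0(P)^*$ is $24\pi$-Lipschitz, has the same end points, and is mapped to $1$ by $\ev_0$. Put $Q_2'=Q_2\otimes M_k$. Lemma \ref{Tower} now gives a unitary $v'\in\cF(D\otimes Q_2')$ with
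\[\ev_0(v')=1,\qquad w'\,(\alpha\otimes\Ad s_k)(v')\approx_{24\pi/k}v'.\]
We treat $w''$ in the same way, using $\ev_1$ and the automorphism $\Ad w'\circ(\alpha\otimes\id)$, which preserves the kernel of $\ev_1$. With $Q_3'=Q_3\otimes M_l$, we get a unitary $v''\in\cF(D\otimes Q_3')$ with
\[\ev_1(v'')=1,\qquad w''w'\,(\alpha\otimes\Ad s_l)(v'')\,w'^*\approx_{24\pi/l}v''.\]
Put $v=v''v'\in\cF(D\otimes Q_2'\otimes Q_3')$. Since $s_k$ commutes with $v''$ and $s_l$ with $v'$, multiplying the two estimates gives
\begin{equation}\label{est}
w\,(\alpha\otimes\Ad(s_k\otimes s_l))(v)\approx_\e v.
\end{equation}

Represent $v'$ and $v''$ by sequences of unitary functions with $v_j'(0)=1$ and $v_j''(1)=1$. Extend $v_j=v_j''v_j'$ to $[-1,2]$, making it constant on $[-1,0]$ and on $[1,2]$. Then $v_j\in A\otimes\Zj\otimes E$, where
\[E=\{f\in C([-1,2],Q_2'\otimes Q_3');\ f(-1)\in1\otimes Q_3',\ f(2)\in Q_2'\otimes1\}.\]
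Let $z\in E$ be a unitary which equals $s_k\otimes s_l$ on $[0,1]$, moves only the first factor from $1$ to $s_k$ on $[-1,0]$, and moves only the second from $s_l$ to $1$ on $[1,2]$. On these two intervals the moving factor commutes with $v_j$. So (\ref{est}) holds in $\cF(\Zj\otimes E)$ with $z$ in place of $s_k\otimes s_l$. Finally, $E$ embeds unitally in $\Zj$ \cite[Proposition 3.3]{RW}, and hence so does $\Zj\otimes E$.
\end{proof}

Taking $A_0=\C1$ and $\alpha=\id$, and using Lemma \ref{Comm}, we get the following.

\begin{corollary}\label{Single}
If $u\in SU(A)$ or $u\in CU(A)$, then $u\otimes1$ is a norm limit of single commutators of unitaries in $A\otimes\Zj$.
\end{corollary}

\begin{theorem}\label{Stab}
Let $A$ be a unital separable exact $C^*$-algebra, and let $\alpha\in\Aut(A)$ have the $\Zj$-Rohlin property. For every $w\in CU(A_\infty)$ there is $v\in U(A_\infty)$ with $w=v\alpha(v)^*$.
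\end{theorem}
\begin{proof}
Take $A_0=A$, so that $\cF(\C)=A_\infty$. Let $\e>0$. Approximate $w=(w_j)_j$ by a product of commutators, and apply Lemma \ref{Comm} and Proposition \ref{Key}. We obtain $z\in U(\Zj)$ and unitaries $v_j\in A\otimes\Zj$, asymptotically commuting with $A\otimes1$, such that
\[\limsup_j\|w_j(\alpha\otimes\Ad z)(v_j)-v_j\|\leq\e.\]
Let $\varphi:\Zj\to A_\infty$ be given by the $\Zj$-Rohlin property for $z$. The $*$-homomorphism $\Phi:A\otimes\Zj\to A^\infty$, $\Phi(a\otimes b)=a\varphi(b)$, is the identity on $A$ and intertwines $\alpha\otimes\Ad z$ with $\alpha$. Represent $\Phi(v_j)$ by unitaries $(v_{j,m})_m$. If $m_j$ grows fast enough, then $v=(v_{j,m_j})_j$ belongs to $A_\infty$ and $w\alpha(v)\approx_\e v$. Since $\e$ is arbitrary and $A$ is separable, a diagonal argument gives an exact solution.
\end{proof}

\section{Classification up to outer conjugacy}
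In this section $A$ is unital, separable, exact and $\Zj$-stable. Conditions (i)--(iii) are those of Theorem \ref{ThmB}.

\begin{lemma}\label{Incr}
Every $\theta\in N(A)$ satisfies {\rm(ii)}.
\end{lemma}
\begin{proof}
Let $\mathcal S$ be the group of sequences $u=(u_n)$ of unitaries such that $\Ad u_n$ converges pointwise to an automorphism. It maps onto $\AInn(A)$. For a sequence of indices $l=(l_n)$ tending to infinity, put $u_l=(u_{l_n})_n\in A^\infty$. All the $u_l$ implement the same automorphism of $A$.

Fix $l$ and $m$. Then $d(u)=u_l^*u_m$ lies in $U(A_\infty)$, and
\[d(uv)=v_l^*d(u)v_l\cdot d(v),\qquad u,v\in\mathcal S.\]
As $d(u)$ is central, we can choose $k_n\to\infty$ so slowly that $v_k$ commutes with $d(u)$. Then $v_l^*d(u)v_l$ is the conjugate of $d(u)$ by $v_l^*v_k\in U(A_\infty)$. Thus $d$ induces a homomorphism from $\mathcal S$ to the abelianization of $U(A_\infty)$. It vanishes on the subgroup generated by $[\mathcal S,\mathcal S]$ and the constant sequences. This subgroup does not depend on $l,m$, and it maps onto $N(A)$.
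\end{proof}

We now run the intertwining argument of \cite{EK}.

\begin{proposition}\label{EK}
Suppose that $\alpha,\beta\in\Aut(A)$ have the $\Zj$-Rohlin property and that $\beta\circ\alpha^{-1}$ satisfies {\rm(ii)}. Then $\beta=\Ad u\circ\delta\circ\alpha\circ\delta^{-1}$ for some $u\in U(A)$ and $\delta\in\AInn(A)$.
\end{proposition}
\begin{proof}
Let $u_n$ be as in (ii). If $l_n,m_n\to\infty$, then $(u_{l_n}u_{m_n}^*)_n$ also lies in $CU(A_\infty)$, being the image of $(u_{m_n}^*u_{l_n})_n$ under the automorphism $\Ad(u_{l_n})_n$ of $A_\infty$. Arguing by contradiction, we obtain the following from Theorem \ref{Stab}.

\smallskip
$(*)$ For every finite $F\subset A$ and $\e>0$ there is $n_0$ such that, for all $l,m\geq n_0$, there are unitaries $v,v'$ commuting with $F$ up to $\e$ and satisfying
\[u_l^*u_m\approx_\e v\alpha(v)^*,\qquad u_lu_m^*\approx_\e v'\beta(v')^*.\]

Let $F_k$ be increasing finite sets with dense union in $A$. We choose $n_1<n_2<\cdots$ and unitaries $v_k,v_k'$. Write $x_j=u_{n_j}$, $V_k=v_k\cdots v_1$, $V_k'=v_k'\cdots v_1'$ and $V_0=V_0'=1$. We require that
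\[x_{2k}^*x_{2k+1}\approx_{2^{-k}}v_k\alpha(v_k)^*,\qquad x_{2k+1}x_{2k+2}^*\approx_{2^{-k}}v_k'\beta(v_k')^*.\]
We also require that $v_k$ commutes up to $2^{-k}$ with
\[G_k=F_k\cup\Ad V_{k-1}(F_k)\cup\{\alpha(V_{k-1})V_{k-1}^*\},\]
and $v_k'$ with the set $G_k'$ defined likewise from $\beta$ and $V_{k-1}'$. To achieve this, start with $n_1=1$. At stage $k$, choose $n_{2k}$ beyond the bound that $(*)$ gives for $(G_k,2^{-k})$. If $k\geq2$, we can now pick $v_{k-1}'$, which determines $G_k'$. Choose $n_{2k+1}$ beyond the bound for $(G_k',2^{-k})$, and then pick $v_k$.

Both $\Ad V_k$ and $\Ad V_k^*$ converge pointwise, so $\gamma=\lim\Ad V_k$ belongs to $\AInn(A)$. The same holds for $\gamma'=\lim\Ad V_k'$. Put
\[a_k=x_1x_2^*x_3\cdots x_{2k}^*x_{2k+1},\qquad b_k=a_kx_{2k+2}^*,\qquad c_k=a_k\alpha(V_k)V_k^*.\]
Then
\[c_k\approx_{2^{-k}}a_{k-1}v_k\,\alpha(V_{k-1})V_{k-1}^*\,v_k^*\approx_{2^{-k}}c_{k-1},\]
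so $c_k$ converges to a unitary $c$. It follows that
\[\Ad a_k\circ\alpha=\Ad c_k\circ\Ad V_k\circ\alpha\circ\Ad V_k^*\longrightarrow\Ad c\circ\gamma\circ\alpha\circ\gamma^{-1}.\]
In the same way $\Ad b_k\circ\beta\to\Ad c'\circ\gamma'\circ\beta\circ\gamma'^{-1}$ for a unitary $c'$. The two limits agree, because $\Ad x_{2k+2}^*\circ\beta\to\alpha$. Take $\delta=\gamma'^{-1}\circ\gamma$.
\end{proof}

\begin{lemma}\label{Gen}
Let $\alpha\in\Aut(A)$. For a comeagre set of pairs $(\gamma,\delta)$ in the Polish group $\AInn(A)^2$, the automorphism $\alpha\circ[\gamma,\delta]$ has the $\Zj$-Rohlin property.
\end{lemma}
\begin{proof}
Fix $z\in U(\Zj)$, finite sets $F\subset A$ and $G\subset\Zj$, and $\e>0$. Let $O$ be the open set of $\beta\in\Aut(A)$ for which some unital $*$-homomorphism $\psi:\Zj\to A$ satisfies
\[\|\psi(b)a-a\psi(b)\|<\e,\quad\|\beta(\psi(b))-\psi(zbz^*)\|<\e,\qquad a\in F,\ b\in G.\]
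An automorphism lying in a suitable countable family of these sets has the $\Zj$-Rohlin property. So it suffices, given $g,h\in U(A)$, to find $(\gamma,\delta)$ arbitrarily close to $(\Ad g,\Ad h)$ with $\alpha\circ[\gamma,\delta]\in O$.

By $\Zj$-stability there are unital $*$-homomorphisms $\varphi_n:\Zj\to A$ inducing a map $\varphi:\Zj\to A_\infty$. Their subsequences give copies of $\Zj$ in $A_\infty$ commuting with any given separable set. Comparing with such a third copy and using the flip, we see that any two unital $*$-homomorphisms $\Zj\to A_\infty$ are approximately unitarily equivalent.

Choose $w\in U(A_\infty)$ with $\Ad w(\varphi(b))\approx_{\e/4}\alpha^{-1}(\varphi(zbz^*))$ for $b\in G$. Let $\chi:\Zj\to A_\infty$ be a unital $*$-homomorphism whose range commutes with $w$. Choose $x\in U(A_\infty)$ with $\Ad x(\chi(b))\approx_{\e/4}\varphi(b)$ for $b\in G$. Then $xw^*x^*$ commutes with $\varphi(G)$ up to $\e/2$, whence
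\[\alpha\circ\Ad[w,x](\varphi(b))\approx_{3\e/4}\varphi(zbz^*),\qquad b\in G.\]
We have $[gw,hx]=[g,h][w,x]$, and $[g,h]$ commutes with $A_\infty$. Represent $w$ and $x$ by unitaries $w_n$ and $x_n$. Then $\alpha\circ[\Ad(gw_n),\Ad(hx_n)]\in O$ for large $n$, as witnessed by $\varphi_n$. Finally, $(\Ad(gw_n),\Ad(hx_n))\to(\Ad g,\Ad h)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmA}]
Outer conjugate automorphisms have conjugate images in $\Gamma(A)$. Conversely, let $\alpha$ and $\beta$ have the $\Zj$-Rohlin property and conjugate images. Replacing $\alpha$ by a conjugate, we may assume $\beta\circ\alpha^{-1}\in N(A)$. Then Lemma \ref{Incr} and Proposition \ref{EK} apply. The last assertion follows from Lemma \ref{Gen}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmB}]
Clearly (iii) implies (i), and (i) implies (ii) by Lemma \ref{Incr}. Assume (ii). Applying Lemma \ref{Gen} to both $\id$ and $\theta$, we find $\alpha\in\AInn(A)$ such that $\alpha$ and $\theta\circ\alpha$ have the $\Zj$-Rohlin property. By Proposition \ref{EK}, $\theta=\Ad u\circ[\delta,\alpha]$ with $\delta\in\AInn(A)$.
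\end{proof}

\section{Computations of the invariant}
The first result applies, for instance, to the infinite tensor power of the reduced $C^*$-algebra of a non-abelian free group of finite rank.

\begin{corollary}
Let $B=\bigotimes_{n\in\N}B_n$, where each $B_n$ is unital, separable and exact and has at most one tracial state. Let $\theta=\bigotimes_n\Ad u_n$, where $u_n\in U(B_n)$ is connected to $1$. Then $(\theta\circ\alpha)\otimes\sigma$ is outer conjugate to $\alpha\otimes\sigma$ for every $\alpha\in\Aut(B)$.
\end{corollary}
\begin{proof}
After multiplying by scalars, $u_n\in SU(B_n)$. By Corollary \ref{Single}, $u_n\approx_{2^{-n}}[x_n,y_n]$ for unitaries $x_n,y_n\in B_n\otimes\Zj$. In $B\otimes\Zj\cong\bigotimes_n(B_n\otimes\Zj)$, the product of the $u_n[x_n,y_n]^*$ converges to a unitary $u$. So
\[\theta\otimes\id=\Ad u\circ\Big[\bigotimes_n\Ad x_n,\ \bigotimes_n\Ad y_n\Big]\in N(B\otimes\Zj),\]
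and Theorem \ref{ThmA} applies.
\end{proof}

Now let $B$ be a unital AF algebra, the closure of an increasing sequence of finite dimensional unital subalgebras $B_n$. Put $A=B\otimes\Zj$, $D_n=B\cap B_n'$ and $C_n=A\cap B_n'=D_n\otimes\Zj$. For a unital algebra $C$ of stable rank one with $K_1(C)=0$, the determinant identifies $U(C)/CU(C)$ with the quotient of $\Aff T(C)$ by the closure of the image of $K_0(C)$ \cite[Section 3]{Th}. Hence
\[H_n:=U(C_n)/CU(C_n)\cong U(D_n)/CU(D_n)\cong\Aff T(D_n)/\overline{K_0(D_n)}.\]
The inclusions give maps $H_{n+1}\to H_n$. Recall that ${\varprojlim}^1H_n$ is the quotient of $\prod H_n$ by the sequences $(c_n^{-1}c_{n+1})_n$ with $c_n\in H_n$.

\begin{theorem}\label{AF}
There is an isomorphism $\AInn(A)/N(A)\cong{\varprojlim}^1H_n$.
\end{theorem}
\begin{proof}
For $\theta\in\AInn(A)$, choose unitaries $u_n$ with $\Ad u_n=\theta$ on $B_n$. Let $\kappa(\theta)$ be the class of $(u_n^*u_{n+1})_n$. Any other choice has the form $u_nc_n$ with $c_n\in U(C_n)$, so $\kappa$ is well defined. We may also arrange $\Ad u_n\to\theta$. Then $\Ad u_n^*\circ\theta=\lim_m\Ad(u_n^*u_m)$ acts trivially on $H_n$. If $u_n'$ is a choice for $\theta'$, then $\theta(u_n')u_n$ is a choice for $\theta\circ\theta'$, with increments
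\[(\Ad u_n^*\circ\theta)(u_n'^*u_{n+1}')\cdot u_n^*u_{n+1}.\]
So $\kappa$ is a homomorphism, and it vanishes on $N(A)$.

Suppose that $\kappa(\theta)$ is trivial. Multiplying $u_n$ by unitaries of $D_n$, which form a central sequence, we may assume $u_n^*u_{n+1}\in CU(C_n)$. Let $w_n=u_{l_n}^*u_{m_n}$, where $k_n=\min(l_n,m_n)\to\infty$. Then $w_n\in CU(C_{k_n})$ and $w=(w_n)_n\in A_\infty$. There are unital $*$-homomorphisms $\Zj\otimes\Zj\to\Zj$ which approximate the identity on the first factor. So Corollary \ref{Single} shows that $w_n$ is a limit of commutators in $U(C_{k_n})$. Thus $w=[x,y]$ with $x,y\in U(A^\infty\cap B')$.

Take a unital copy $\chi(\Zj)\subset A_\infty$ commuting with $x$ and $y$. The algebra generated by $1\otimes\Zj$ and $\chi(\Zj)$ commutes with $B$ and $w$. It contains unitaries $s$ such that $\Ad s(\chi(b))$ is close to $1\otimes b$ for $b$ in a given finite set. Then $w=[sxs^*,sys^*]$, and both entries commute with $B$ and almost commute with these $1\otimes b$. By a diagonal argument, $w$ is a commutator in $U(A_\infty)$. Theorem \ref{ThmB} gives $\theta\in N(A)$.

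For surjectivity let $w_n\in U(D_n)$. A sequence $y_n\in U(D_n)$ with $\sum\|y_n-1\|<\infty$ has trivial class, as is seen from $c_n=(y_ny_{n+1}\cdots)^{-1}$. So we may assume $w_n\in\bigcup_mB_m$. Choose $1=n_1<n_2<\cdots$ with $w_n\in B_{n_{j+2}}$ for $n<n_{j+1}$. Writing $(w_n)$ as a product of two sequences, we may assume that $w_n=1$ on every other block $n_j\leq n<n_{j+1}$. The products over the blocks then commute with each other. Hence, with $u_n=w_1\cdots w_{n-1}$, both $\Ad u_{n_j}$ and $\Ad u_{n_j}^*$ converge pointwise. The automorphism $\theta=\lim_j\Ad u_{n_j}$ agrees with $\Ad u_n$ on $B_n$, so $\kappa(\theta)$ is the class of $(w_n)$.
\end{proof}

\begin{example}\label{Ex}
Let $B$ be the algebra of sequences $(b_k)$ in $M_2$ which converge to a diagonal matrix. Let $B_n$ consist of those which are constant and diagonal for $k>n$. Then $D_n$ is commutative. Its unitaries are the sequences $\mu_k\operatorname{diag}(1,\lambda_k)$, where $\mu$ and $\lambda$ belong to the group $c(\T)$ of convergent sequences in $\T$, and $\lambda_k=1$ for $k\leq n$. The $\mu$-part is a constant tower. On the $\lambda$-part, taking the product over $n$ gives
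\[\AInn(B\otimes\Zj)/N(B\otimes\Zj)\cong\T^\N/c(\T).\]
For any $\lambda\in\T^\N$, let $\theta_\lambda\in\Aut(B)$ be conjugation by $(\operatorname{diag}(1,\lambda_k))_k$. Taking for $u_n$ the first $n$ of these unitaries followed by $1$'s, we see that $\theta_\lambda\otimes\sigma$ corresponds to the class of $\lambda$. As $u_n^*u_{n+1}$ is connected to $1$ in $U(D_n)$, $\theta_\lambda$ is asymptotically inner.

So the automorphisms $\theta_\lambda\otimes\sigma$ all have the $\Zj$-Rohlin property and are all asymptotically unitarily equivalent. If $\lambda$ alternates between $1$ and $e^{2\pi i/q}$, the image of $\theta_\lambda\otimes\sigma$ in $\Gamma(B\otimes\Zj)$ has order $q$. For different $q$ these automorphisms are therefore not outer conjugate.
\end{example}

\end{document}
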